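\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Eigenfunction and Bochner Riesz estimates for discontinuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Our aim is to prove sharp $L^\infty$ estimates for the eigenfunctions of second order elliptic operators whose coefficients jump, as they do in composite and stratified media, and to deduce sharp estimates for the associated Bochner Riesz means. The operators are
\begin{equation}\label{1.1}
Lu=-\rho^{-1}\operatorname{div}(a\nabla u),\qquad C_0^{-1}\le \rho\le C_0,\quad C_0^{-1}I\le a\le C_0I,
\end{equation}
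with $a$ real and symmetric. The Laplacian of a metric $g$ is the case $\rho=\sqrt{\det g}$, $a=\rho g^{-1}$.

To treat interfaces, boundaries and corners together we work on a compact polyhedron $M$ of dimension $n\ge2$. We realize $M$ as a union of closed $n$-dimensional faces of the standard simplex $\{x\in\R^\ell: x_i\ge0,\ \sum x_i=1\}$, and we call these faces, and all of their subfaces, the simplices of $M$. The gradient and the measure $dx$ are the Euclidean ones on each $n$-simplex, and $B(x,r)=\{y\in M:|x-y|<r\}$. Let $Z$ be a union of simplices, possibly empty, and let $\mathcal H$ be the closure of the Lipschitz functions vanishing on $Z$ in the norm $\|u\|_2+\|\nabla u\|_2$. Then $L$ is the self-adjoint operator on $L^2(\rho\,dx)$ defined by the form $\int a\nabla u\cdot\nabla\bar u\,dx$ on $\mathcal H$. This imposes Dirichlet conditions on $Z$, Neumann conditions on the rest of the boundary, and the usual transmission conditions across interfaces. If $\{e_j\}$ is an orthonormal basis with $Le_j=\lambda_j^2e_j$, $\lambda_j\ge0$, and $e_j(f)$ is the projection of $f$ onto $e_j$, the unit band spectral projections are
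$$\chi_\lambda f=\sum_{|\lambda_j-\lambda|\le1}e_j(f).$$
Our first result is that, for piecewise smooth coefficients, they satisfy the same bounds as on a smooth closed manifold.

\begin{theorem}\label{theorem1}
Suppose that the restrictions of $a$ and $\rho$ to the interior of each $n$-simplex are $C^3$ up to the boundary of that simplex. Then
\begin{equation}\label{1.2}
\|\chi_\lambda f\|_\infty\le C\lambda^{(n-1)/2}\|f\|_2,\qquad\lambda\ge1.
\end{equation}
Moreover, uniformly in $x\in M$,
\begin{equation}\label{1.3}
\|\chi_\lambda f\|_{L^2(B(x,r))}\le Cr^{1/2}\|f\|_2,\qquad r\ge\lambda^{-1}.
\end{equation}
\end{theorem}

No relation is assumed between the coefficients on different simplices. By taking a smooth triangulation one sees that the theorem covers transmission problems across smooth interfaces, with anisotropic jumps of any size. It also covers junctions of several materials, manifolds with corners, mixed boundary conditions and branched complexes. The exponent in \eqref{1.2} is optimal for every $L$. Indeed, by the minimax principle at least $c\lambda^n$ of the $\lambda_j$ lie below $\lambda$ when $\lambda$ is large, and the rank of $\chi_\lambda$ is at most $C\|\chi_\lambda\|_{2\to\infty}^2$.

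For smooth closed manifolds \eqref{1.2} goes back to Avakumovi\'c, Levitan and H\"ormander \cite{H}, and \eqref{1.3} is due to Sogge \cite{S3}. For smooth boundaries, Grieser \cite{G} proved the $L^\infty$ bound for eigenfunctions, and \eqref{1.2} was obtained by Sogge \cite{S2} and Xu \cite{X}. Smith \cite{Sm} proved \eqref{1.2} for Lipschitz coefficients. Below Lipschitz regularity it is false in general. Koch, Smith and Tataru \cite{KST} showed that the correct exponent for $C^s$ coefficients, $s<1$, is $(n-s)/2$, and there were earlier examples of concentration by Davies \cite{D2} and by Castro and Zuazua \cite{CZ}.

In the presence of corners, Blair, Ford and Marzuola \cite{BFM} proved spectral cluster estimates for flat polygons. Christianson and Toth \cite{CT} proved \eqref{1.3} for eigenfunctions of piecewise smooth convex planar domains when $r=\lambda^{-\theta}$, $\theta<1$. The related work on discontinuous coefficients relies on separation of variables. Frey and Schippa \cite{FS} and Lee and Rose \cite{LR} obtained Bochner Riesz estimates for operators $\sum\partial_ja_j(x_j)\partial_j$ with rough $a_j$, and concentration of eigenfunctions in media depending on one variable is studied in \cite{BBD}. As far as we know, \eqref{1.2} was open even for two homogeneous materials separated by a general smooth interface.

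Our proof makes no reference to reflected, refracted or diffracted rays. We dilate a spectral cluster about a point near which $M$ is a cone. Dilates whose parameters differ by multiples of $\lambda^{-1}$ turn out to be almost orthogonal, while about $1/r$ of them are nearly equal on a ball of radius $r$. These two facts force \eqref{1.3}. The positivity behind the argument is that of the virial identity and of Mourre's method \cite{M}, and we exploit it by means of Hilbert's inequality, much as in the mean value theorem of Montgomery and Vaughan \cite{MV}.

Our second result allows infinitely many interfaces, provided that they are parallel. Say that $L$ is \emph{layered} if $Z=\emptyset$ and every point of $M$ has a neighborhood with bi-Lipschitz coordinates $(x',x_n)$, ranging over an open cube in $\R^{n-1}\times\R$, in which the coefficients $b=a,\rho$ satisfy
\begin{equation}\label{1.4}
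|b(x',x_n)-b(y',x_n)|\le C_0|x'-y'|.
\end{equation}
They need only be measurable in $x_n$. We shall also consider the additional condition that, in these coordinates,
\begin{equation}\label{1.5}
\sum_i\sup_{x'}|b(x',t_{i+1})-b(x',t_i)|\le C_0\quad\text{whenever } t_1<t_2<\cdots.
\end{equation}

\begin{theorem}\label{theorem2}
Let $L$ be layered. If \eqref{1.5} holds, then so does \eqref{1.2}. Without \eqref{1.5} one has, for $n\ne4$,
\begin{equation}\label{1.6}
\|\chi_\lambda f\|_\infty\le C\lambda^{\alpha(n)}\|f\|_2,\quad\lambda\ge1,\qquad
\alpha(n)=\max\Bigl\{\frac{n-1}2,\ \frac{2n+1}6\Bigr\},
\end{equation}
and for $n=4$ the same bound with an extra factor $\log2\lambda$. The exponent $\alpha(n)$ cannot be lowered in any dimension.
\end{theorem}

Thus for $n\ge5$ the classical bound \eqref{1.2} requires no regularity at all across the layers, while for $n=2$ and $n=3$ the sharp exponents are $5/6$ and $7/6$. We do not know whether the logarithm is needed when $n=4$.

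Finally, consider the Bochner Riesz means
$$S_\lambda^\delta f=\sum_{\lambda_j\le\lambda}\bigl(1-\lambda_j^2/\lambda^2\bigr)^\delta e_j(f).$$
For smooth metrics they are uniformly bounded on $L^1$ when $\delta>(n-1)/2$, by Sogge \cite{S1}, \cite{S2}, and this index cannot be lowered even on a flat torus. It is not changed by jumps in the coefficients.

\begin{theorem}\label{theorem3}
Let $L$ be as in Theorem \ref{theorem1}, or let $L$ be layered and satisfy \eqref{1.5}. Then for $\delta>(n-1)/2$
\begin{equation}\label{1.7}
\|S_\lambda^\delta f\|_p\le C\|f\|_p,\qquad 1\le p\le\infty,\quad\lambda\ge1.
\end{equation}
For an arbitrary layered $L$, \eqref{1.7} holds when $\delta>\alpha(n)$, and so for all $\delta>(n-1)/2$ if $n\ge4$.
\end{theorem}

Here we use the method of \cite{S2}, which needs only bounds for spectral projections and finite propagation speed. We make no claim that the index $\alpha(n)$ in Theorem \ref{theorem3} is optimal for $n=2,3$.

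Throughout, $C$ and $c$ are positive constants, independent of $\lambda$, whose values may change from line to line.

\section{$L^\infty$ estimates for piecewise smooth coefficients}

This section contains the proof of Theorem \ref{theorem1}. We use two standard facts which require nothing of the coefficients beyond \eqref{1.1}. First, Nash's inequality holds on each simplex and hence on $M$, so $\|e^{-tL}\|_{2\to\infty}\le C(1+t^{-n/4})$ (see \cite[\S2.4]{D1}). Integrating in $t$ gives
\begin{equation}\label{2.1}
\|(1+\lambda^{-2}L)^{-n}\|_{2\to\infty}\le C\lambda^{n/2},\qquad\lambda\ge1.
\end{equation}
Second, $\cos t\sqrt L$ enlarges supports by a distance of at most $C|t|$. This is equivalent to the Davies--Gaffney estimate (see \cite{Si}), which holds because $\mathcal H$ is preserved by multiplication by Lipschitz functions. Hence, if $\psi$ is an even Schwartz function,
\begin{equation}\label{2.2}
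\operatorname{supp}\hat\psi\subset[-r,r]\ \Longrightarrow\ \psi(\sqrt L)\text{ enlarges supports by at most }Cr.
\end{equation}

For $1\le\tau\le\lambda$ let $\chi_{\lambda,\tau}$ be the spectral projection of $\sqrt L$ onto $[\lambda-\tau,\lambda+\tau]$. Put
$$Du=(u,\lambda^{-1}\nabla u),\qquad q(u,\phi)=\int\bigl(a\nabla u\cdot\nabla\bar\phi-\lambda^2\rho\,u\bar\phi\bigr)\,dx.$$
If $u=\chi_\lambda f$ and $\|f\|_2\le c$, then by the spectral theorem
\begin{equation}\label{2.3}
\|Du\|_2\le1,\qquad|q(u,\phi)|\le\lambda\|D\phi\|_2\quad\text{for all }\phi\in\mathcal H.
\end{equation}
We write
$$m(x,r)=r^{-1/2}\|u\|_{L^2(B(x,r))}.$$
Theorem \ref{theorem1} will follow from the next two results.

\begin{lemma}\label{lemma2.1}
For any $L$ as in \eqref{1.1} and $1\le\tau\le\lambda$,
$$\|\chi_{\lambda,\tau}\|_{2\to\infty}\le C\lambda^{n/2}\sup_{x\in M}\|\mathbf 1_{B(x,1/\lambda)}\chi_{\lambda,\tau}\|_{2\to2}.$$
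\end{lemma}

\begin{proposition}\label{prop2.2}
Let $L$ be as in Theorem \ref{theorem1}. There are constants $0<R_0\le1$ and $C$ with the following property. If $R\le R_0$ and every simplex which meets $B(z,R)$ contains $z$, then every $u\in\mathcal H$ satisfying \eqref{2.3} obeys
\begin{equation}\label{2.4}
m(z,r)\le C\bigl(m(z,R)+1\bigr),\qquad\lambda^{-1}\le r\le R.
\end{equation}
\end{proposition}

Let us see why these suffice. By the lemma we only need to prove \eqref{1.3}, that is, $m(x,r)\le C$ for $r\ge\lambda^{-1}$. We use induction on the number $k\le n+1$ of nonzero coordinates of $x$. Let $d$ be the smallest of these coordinates and let $R=R_0d$. If a simplex does not contain $x$, then some coordinate which is positive at $x$ vanishes on it, and so the simplex misses $B(x,d)$. Thus \eqref{2.4} applies at $x$, and it remains to treat $r\ge\max(R,\lambda^{-1})$. If $k=1$, then $R=R_0$ and the bound is trivial. If $k>1$, replace the coordinate $d$ by zero and add $d$ to another nonzero coordinate. This gives a point $z\in M$ with $k-1$ nonzero coordinates and $|x-z|\le2d$. Then $B(x,r)\subset B(z,(1+2/R_0)r)$, and the induction hypothesis gives the bound.

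\medskip

\noindent{\bf Proof of Lemma \ref{lemma2.1}:} We argue as in \cite{S3}. Choose an even Schwartz function $\psi$ with $\psi\ge1$ on $[-2,2]$, and with $\hat\psi$ supported so close to the origin that $\Psi=\psi(\sqrt L/\lambda)$ enlarges supports by less than $1/(2\lambda)$. We can write $\chi_{\lambda,\tau}f=\Psi v$, where $v=\chi_{\lambda,\tau}v$ and $\|v\|_2\le C\|f\|_2$. On $B(x,1/(2\lambda))$ we have $\Psi v=\Psi(\mathbf 1_{B(x,1/\lambda)}v)$, and $\|\Psi\|_{2\to\infty}\le C\lambda^{n/2}$ by \eqref{2.1}. \qed

\medskip

\noindent{\bf Proof of Proposition \ref{prop2.2}:} We begin with two remarks about cutoffs. If $\eta$ is real and Lipschitz, then
$$q(\eta u,\phi)-q(u,\eta\phi)=\int\bigl(u\,a\nabla\eta\cdot\nabla\bar\phi-\bar\phi\,a\nabla u\cdot\nabla\eta\bigr)\,dx,$$
and so
\begin{equation}\label{2.5}
|q(\eta u,\phi)-q(u,\eta\phi)|\le C\lambda\|\nabla\eta\|_\infty\|Du\|_{L^2(\operatorname{supp}\eta)}\|D\phi\|_2.
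\end{equation}
Also, $q(\eta u,\eta u)=\operatorname{Re}q(u,\eta^2u)+\int|u|^2a\nabla\eta\cdot\nabla\eta\,dx$. Together with \eqref{2.3} this gives the Caccioppoli inequality
\begin{equation}\label{2.6}
\|Du\|_{L^2(B(x,r))}\le C\bigl(\|u\|_{L^2(B(x,2r))}+\lambda^{-1}\bigr),\qquad r\ge\lambda^{-1}.
\end{equation}

Translate $z$ to the origin and write $B_r=B(0,r)$ and $m(r)=m(0,r)$. We may assume that $R\ge8/\lambda$, since \eqref{2.4} is trivial for $r\ge R/8$. A ray from the origin can leave a simplex containing the origin only through a face which does not contain it, and no such face meets $B_R$. Therefore each simplex agrees with a cone inside $B_R$. Consequently the dilations
$$T_sf(x)=e^{ns/2}f(e^sx),\qquad|s|\le1/2,$$
map functions in $\mathcal H$ supported in $B_{R/2}$ to functions in $\mathcal H$ supported in $B_R$, and they preserve $L^2(dx)$ norms. We denote the $L^2(dx)$ inner product by $\langle\cdot,\cdot\rangle$.

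Let $w=\eta u$, where $0\le\eta\le1$ is supported in $B_{R/2}$, equals one on $B_{R/4}$, and satisfies $|\nabla\eta|\le C/R$. Put
$$E=\|u\|_{L^2(B_R)}+R\le R^{1/2}(m(R)+1),\qquad h=(\lambda R)^{-1}.$$
By \eqref{2.3}, \eqref{2.5} and \eqref{2.6}, $\|Dw\|_2\le CE$ and $|q(w,\phi)|\le C\lambda^2hE\|D\phi\|_2$. By the Riesz representation theorem there is a pair $G=(G^0,G^1)\in L^2$ such that
\begin{equation}\label{2.7}
-\lambda^{-2}q(w,\phi)=h\langle G,D\phi\rangle\quad\text{for }\phi\in\mathcal H,\qquad\|G\|_2\le CE.
\end{equation}

Set $W_s=D(T_sw)$ and $s_j=jh$. The main step is to show that there is a constant $0<\sigma\le1/2$, depending only on the coefficients, such that
\begin{equation}\label{2.8}
\Bigl\|\sum_{0\le s_j\le\sigma}c_jW_{s_j}\Bigr\|_2\le CE\Bigl(\sum|c_j|^2\Bigr)^{1/2}.
\end{equation}
For $0\le s,t\le\sigma$, take $\phi=T_{t-s}w$ in \eqref{2.7}, substitute $e^sx$ for $x$, and multiply by $e^s$. Since $\nabla T_s=e^sT_s\nabla$, the result is
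\begin{equation}\label{2.9}
\langle A_sW_s,W_t\rangle=h\langle G_s,W_t\rangle,
\end{equation}
where, on $B_{R/2}$,
$$A_s(x)=\diag\bigl(e^s\rho(e^sx),\,-e^{-s}a(e^sx)\bigr),\qquad G_s=(e^sT_sG^0,\,T_sG^1).$$
The $L^2$ norms of $W_s$ and $G_s$ are at most $CE$. Interchange $s$ and $t$ in \eqref{2.9}, take complex conjugates, and subtract. In terms of
$$K(s,t)=\frac{A_s-A_t}{s-t}=\int_0^1\dot A_{t+\theta(s-t)}\,d\theta,$$
we get
$$\langle K(s_j,s_k)W_{s_j},W_{s_k}\rangle=\frac{\langle G_{s_j},W_{s_k}\rangle-\langle W_{s_j},G_{s_k}\rangle}{j-k},\qquad j\ne k.$$
Hilbert's inequality, applied to each coordinate in an orthonormal basis, says that for vectors in a Hilbert space
$$\Bigl|\sum_{j\ne k}\frac{\langle f_j,g_k\rangle}{j-k}\Bigr|\le\pi\Bigl(\sum\|f_j\|^2\Bigr)^{1/2}\Bigl(\sum\|g_k\|^2\Bigr)^{1/2}.$$
Estimating the terms with $j=k$ trivially, we conclude that
\begin{equation}\label{2.10}
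\Bigl|\sum_{j,k}c_j\bar c_k\langle K(s_j,s_k)W_{s_j},W_{s_k}\rangle\Bigr|\le CE^2\qquad\text{if }\sum|c_j|^2\le1.
\end{equation}

The points $x$ and $e^sx$ lie in the same simplex. So, in spite of the jumps in $a$ and $\rho$, the matrices $A_s$ have three bounded derivatives in $s$, and $\partial_sK$, $\partial_tK$ and $\partial_s\partial_tK$ are bounded. Furthermore, if $R_0$ is small,
$$K(0,0)=\diag(\rho+x\cdot\nabla\rho,\ a-x\cdot\nabla a)\ge cI.$$
Let $\Lambda<\infty$ be the supremum of the left side of \eqref{2.8} over $\sum|c_j|^2\le1$. For such $c_j$, the tails $Y(s)=\sum_{s\le s_j\le\sigma}c_jW_{s_j}$ satisfy $\|Y(s)\|_2\le\Lambda$. By the fundamental theorem of calculus in each variable, the sum in \eqref{2.10} equals
\begin{multline*}
\langle K(0,0)Y(0),Y(0)\rangle+\int_0^\sigma\langle\partial_sK(s,0)Y(s),Y(0)\rangle\,ds\\
+\int_0^\sigma\langle\partial_tK(0,t)Y(0),Y(t)\rangle\,dt+\int_0^\sigma\!\!\int_0^\sigma\langle\partial_s\partial_tK(s,t)Y(s),Y(t)\rangle\,ds\,dt.
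\end{multline*}
Taking the supremum over the $c_j$ gives $c\Lambda^2\le CE^2+C\sigma\Lambda^2$. This proves \eqref{2.8} if $\sigma$ is small.

To finish, let $\lambda^{-1}\le r\le R/8$ and $0<\eps\le\sigma$. Let $v$ be the average of the functions $T_{s_j}w$ with $0\le s_j\le\eps/(\lambda r)$. There are at least $\eps R/r$ of these, so by \eqref{2.8}
$$\|v\|_2\le C\bigl(r/(\eps R)\bigr)^{1/2}E\le C\eps^{-1/2}r^{1/2}(m(R)+1).$$
On the other hand, $\partial_sT_sw=T_s(\frac n2w+x\cdot\nabla w)$ and $w=u$ on $B_{2r}$. Hence $\|\partial_sT_sw\|_{L^2(B_r)}\le C\lambda r\|Du\|_{L^2(B_{2r})}$ for $0\le s\le\sigma$, and by \eqref{2.6}
$$\|u-v\|_{L^2(B_r)}\le C\eps\|Du\|_{L^2(B_{2r})}\le C\eps\bigl(\|u\|_{L^2(B_{4r})}+\lambda^{-1}\bigr).$$
Adding these bounds and dividing by $r^{1/2}$, we find that
$$m(r)\le C\eps^{-1/2}(m(R)+1)+C\eps\,m(4r),$$
with $C$ independent of $\eps$. For $R/8\le r\le R$ we have $m(r)\le\sqrt8\,m(R)$. Take the supremum over $\lambda^{-1}\le r\le R$, which is finite, and fix $\eps$ so small that the last term can be absorbed. This gives \eqref{2.4}. \qed

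\section{$L^\infty$ estimates for layered media}

We turn to Theorem \ref{theorem2}. The upper and lower bounds are contained in the following two results.

\begin{proposition}\label{prop3.1}
Let $a$ and $\rho$ satisfy \eqref{1.1} and \eqref{1.4} on $\R^n$. Let $\lambda\ge1$, let $u\in H^1(\R^n)$ satisfy \eqref{2.3} with $\mathcal H=H^1(\R^n)$, and let $B$ be a ball of radius $\lambda^{-1}$. Then
\begin{equation}\label{3.1}
\|u\|_{L^2(B)}\le C\lambda^{\alpha(n)-n/2},
\end{equation}
with an extra factor $\log2\lambda$ if $n=4$. If \eqref{1.5} also holds, then $\|u\|_{L^2(B)}\le C\lambda^{-1/2}$. The constants depend only on $n$ and $C_0$.
\end{proposition}

\begin{proposition}\label{prop3.2}
There is a layered operator on the $n$-torus, with $a=I$, for which
$$\limsup_{\lambda\to\infty}\lambda^{-(2n+1)/6}\|\chi_\lambda\|_{2\to\infty}>0.$$
\end{proposition}

Since the exponent is never below $(n-1)/2$, Proposition \ref{prop3.2} shows that $\alpha(n)$ is sharp. Proposition \ref{prop3.1} gives the upper bounds, and it does so for wider bands, as we shall need later. Indeed, let $u=\chi_{\lambda,\tau}f$ with $\|f\|_2=1$. Then $\|Du\|_2\le C$ and $|q(u,\phi)|\le C\lambda\tau\|D\phi\|_2$. By \eqref{2.5} this remains true if we multiply $u$ by a member of a fixed Lipschitz partition of unity, supported inside a closed coordinate cube. Extend the coefficients to $\R^n$ by composing them with the nearest point projection onto the cube. After division by a constant, $\tau^{-n/2}u(x/\tau)$ satisfies \eqref{2.3} with frequency $\lambda/\tau$ and coefficients $a(x/\tau)$, $\rho(x/\tau)$. Neither the extension nor the dilation increases the constants in \eqref{1.1}, \eqref{1.4} and \eqref{1.5}. So Proposition \ref{prop3.1} and Lemma \ref{lemma2.1} yield
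\begin{equation}\label{3.2}
\|\chi_{\lambda,\tau}\|_{2\to\infty}\le C\tau^{n/2}(\lambda/\tau)^{\alpha},\qquad1\le\tau\le\lambda.
\end{equation}
Here $\alpha=(n-1)/2$ if \eqref{1.5} holds. Otherwise $\alpha=\alpha(n)$, and there is an extra factor $\log(2\lambda/\tau)$ if $n=4$. The case $\tau=1$ is the assertion of Theorem \ref{theorem2}.

\medskip

\noindent{\bf Proof of Proposition \ref{prop3.1}:} We may assume that $B$ is centered at the origin and that $\lambda$ is large. By \eqref{2.5} we may also assume that $u$ is supported in a slab $|x_n|<d_0$, where $d_0$ is a small constant.

We shall decompose $u$ according to the frequency $\xi'$ dual to $x'$. If $\gamma\in C_0^\infty(\R^{n-1})$, let $\gamma_\mu$ be the Fourier multiplier with symbol $\gamma(\xi'/\mu)$. Its convolution kernel $k$ satisfies $\int|z||k(z)|\,dz\le C/\mu$. By \eqref{1.4}, its commutators with $a$ and $\rho$ are therefore $O(\mu^{-1})$ on $L^2$. Comparing $q(\gamma_\mu u,\phi)$ with $q(u,\gamma_\mu^*\phi)$, we see that for $\mu\le C\lambda$ the function $v=\gamma_\mu u$ satisfies
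\begin{equation}\label{3.3}
\|Dv\|_2\le C,\qquad|q(v,\phi)|\le C\lambda^2\mu^{-1}\|D\phi\|_2.
\end{equation}

Fix $\beta\in C_0^\infty(\R^{n-1})$ which equals one for $|\xi'|\le1$ and vanishes for $|\xi'|\ge2$. Let $\mu_0\le\lambda$ be a parameter, let $C_1$ be a large constant, and choose $\mu_1=2^l\mu_0\in[C_1\lambda,2C_1\lambda]$. Then
\begin{equation}\label{3.4}
u=\beta_{\mu_0}u+\sum_{\mu}(\beta_\mu-\beta_{\mu/2})u+(1-\beta_{\mu_1})u,
\end{equation}
where $\mu$ runs over $2\mu_0,4\mu_0,\dots,\mu_1$.

The two outer terms are easy to bound. If $v=(1-\beta_{\mu_1})u$, then $\|\nabla v\|_2\ge C_1\lambda\|v\|_2$. For large $C_1$ it follows from \eqref{2.3} and \eqref{3.3} that $c\lambda^2\|Dv\|_2^2\le q(v,v)\le C\lambda\|Dv\|_2$. Using Bernstein's inequality in $x'$ for the first term, we obtain
\begin{equation}\label{3.5}
\|\beta_{\mu_0}u\|_{L^2(B)}\le C(\mu_0/\lambda)^{(n-1)/2},\qquad\|(1-\beta_{\mu_1})u\|_2\le C\lambda^{-1}.
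\end{equation}
For the remaining terms we claim that
\begin{equation}\label{3.6}
\|(\beta_\mu-\beta_{\mu/2})u\|_{L^2(B)}\le C\lambda^{-1/2}(\mu/\lambda)^{(n-4)/2}.
\end{equation}

By a finite partition of unity it is enough to prove this bound for $v=\gamma_\mu u$, where $\gamma$ is supported in a ball of small fixed radius $\eps$ about a point $\omega$ with $1/2\le|\omega|\le2$. We shall compute the flux of $v$ through a suitable family of hypersurfaces.

The field $V=(a^{jn}/a^{nn})_{j<n}$ is bounded, Lipschitz in $x'$ and measurable in $x_n$. Let $\Phi_t$ be the flow of $\dot x'=V(x',t)$, with $\Phi_0$ the identity. The map $(z,t)\mapsto(\Phi_t(z),t)$ is bi-Lipschitz on the slab, and $\Phi_t-\mathrm{id}$ has Lipschitz constant $O(|t|)$. Define $y$ by $y(\Phi_t(z),t)=\omega\cdot z$. Then $y$ is Lipschitz, $y(0)=0$, and almost everywhere
$$\nabla'y=\omega+O(d_0),\qquad\partial_ny+V\cdot\nabla'y=0.$$
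The last equation says that $a\nabla y=(X,0)$ has no $n$-th component. Since $X$ is bounded and $X\cdot\nabla'y=a\nabla y\cdot\nabla y\ge c$, we have $X\cdot\omega\ge c$ if $d_0$ is small.

Let $\kappa=\eps\mu$ and $\theta=(1+\kappa^2y^2)^{-1}$. If we take $\phi=v\arctan(\kappa y)$ in \eqref{3.3} and keep the imaginary part, we get
\begin{equation}\label{3.7}
\kappa\,\Bigl|\operatorname{Im}\int\theta\,\bar v\,X\cdot\nabla'v\,dx\Bigr|\le C\lambda^2\mu^{-1}.
\end{equation}
The function $\nabla'v-i\mu\omega v$ is obtained from $v$ by the multiplier $i(\xi'-\mu\omega)\beta((\xi'-\mu\omega)/\kappa)$, whose kernel is $O(\kappa^n(1+\kappa|z|)^{-N})$ for every $N$. Also,
\begin{equation}\label{3.8}
\theta(x'+z,x_n)\le C(1+\kappa|z|)^2\,\theta(x',x_n).
\end{equation}
By Minkowski's inequality, therefore,
$$\|\theta^{1/2}(\nabla'v-i\mu\omega v)\|_2\le C\eps\mu\|\theta^{1/2}v\|_2,$$
with $C$ independent of $\eps$. If $\eps$ is fixed small enough, the left side of \eqref{3.7} is thus at least $c\kappa\mu\int\theta|v|^2dx$, and so
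\begin{equation}\label{3.9}
\int\theta|v|^2\,dx\le C\lambda^2\mu^{-3}.
\end{equation}
On $B$ we have $\theta\ge c$. Since $v=\beta_{4\mu}v$, \eqref{3.8} and the Schwarz inequality give
$$|v(x)|^2\le C\mu^{n-1}\int(\theta|v|^2)(z,x_n)\,dz,\qquad x\in B.$$
Integrating over $B$ and using \eqref{3.9}, we get $\|v\|_{L^2(B)}^2\le C(\mu/\lambda)^{n-1}\lambda^2\mu^{-3}$, which is \eqref{3.6}.

Now take $\mu_0=\lambda^{2/3}$. The first bound in \eqref{3.5} is then $O(\lambda^{-(n-1)/6})$. The sum of the bounds \eqref{3.6} is $O(\lambda^{-(n-1)/6})$ if $n<4$, $O(\lambda^{-1/2}\log\lambda)$ if $n=4$, and $O(\lambda^{-1/2})$ if $n>4$. This proves \eqref{3.1}.

Suppose finally that \eqref{1.5} holds. We then take $\mu_0=\eps_1\lambda$, with $\eps_1$ a small constant. The sum in \eqref{3.4} now has a bounded number of terms, each of which is $O(\lambda^{-1/2})$ in $L^2(B)$. So it suffices to show that $v=\beta_{\mu_0}u$ satisfies
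\begin{equation}\label{3.10}
\sup_{x_n}\|v(\cdot,x_n)\|_{L^2(\R^{n-1})}\le C.
\end{equation}
For this we use an energy estimate in $x_n$, as is customary for coefficients of bounded variation in one dimension (see, e.g., \cite{BP}).

Let $\mathcal X\subset L^2(\R^{n-1})$ be the space of functions with spectrum in $|\xi'|\le2\mu_0$, and let $\Pi$ be the projection onto it. Define operators on $\mathcal X$, depending on $x_n$, by
$$\mathcal A=\Pi a^{nn},\qquad\mathcal B=\lambda^{-1}\sum_{j<n}\Pi a^{nj}\partial_j,\qquad\mathcal C=\Pi\rho+\lambda^{-2}\sum_{j,k<n}\partial_j\Pi a^{jk}\partial_k.$$
They are bounded and of bounded variation in the operator norm, uniformly in $\lambda$. If $\eps_1$ is small, then $\mathcal A,\mathcal C\ge c$. Write $\dot v=\lambda^{-1}\partial_nv$. By \eqref{3.3} there are $g_0,g_1$ of norm $O(1)$ in $L^2(\R;\mathcal X)$ such that, for all $\phi\in H^1(\R;\mathcal X)$,
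$$\int\bigl(\langle\mathcal A\dot v+\mathcal Bv,\dot\phi\rangle+\langle\mathcal B^*\dot v-\mathcal Cv,\phi\rangle\bigr)\,dx_n
=\lambda^{-1}\int\bigl(\langle g_0,\phi\rangle+\langle g_1,\dot\phi\rangle\bigr)\,dx_n,$$
the left side being $\lambda^{-2}q(v,\phi)$. If $p=\mathcal A\dot v+\mathcal Bv-\lambda^{-1}g_1$, this says that $\dot p=\mathcal B^*\dot v-\mathcal Cv-\lambda^{-1}g_0$. Hence $U=(v,p)$ solves
$$\partial_nU=\lambda JHU+g,\qquad\|U\|_{L^2}+\|g\|_{L^2}\le C,$$
where $J(v,p)=(p,-v)$ and $H=H(x_n)$ is the self-adjoint operator with
$$\langle HU,U\rangle=\langle\mathcal A^{-1}(p-\mathcal Bv),p-\mathcal Bv\rangle+\langle\mathcal Cv,v\rangle.$$
We have $c\le H\le C$, and the variation of $H$ is $O(1)$. Let $\tilde H$ be a mollification of $H$ in $x_n$, on so fine a scale that $\tilde g=g+\lambda J(H-\tilde H)U$ still has $L^2$ norm $O(1)$. Since $J$ is skew-adjoint,
$$\partial_n\langle\tilde HU,U\rangle=\langle(\partial_n\tilde H)U,U\rangle+2\operatorname{Re}\langle\tilde HU,\tilde g\rangle.$$
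Here $\int\|\partial_n\tilde H\|\,dx_n\le C$, the last term has $L^1$ norm $O(1)$, and $U\in H^1$ tends to zero at infinity. Gronwall's inequality now gives \eqref{3.10}. \qed

\medskip

\noindent{\bf Proof of Proposition \ref{prop3.2}:} We combine localization by a periodic structure, as in \cite{CZ}, with a Lipschitz well of the kind used in \cite{SS}.

Let $\rho_0$ be the even function on $\R$ which has period $3\pi/4$ on $[0,\infty)$, equals $1$ on $[0,\pi/2)$, and equals $4$ on $[\pi/2,3\pi/4)$. Let $\psi$ solve $\psi''+\rho_0\psi=0$ with $(\psi,\psi')=(1,0)$ at the origin. Then $(\psi,\psi')$ equals $(0,-1)$ at $\pi/2$ and $(-1/2,0)$ at $3\pi/4$. So $\psi$ is even, and $\psi$ and $\psi'$ decay exponentially. Let $\varphi>0$ be the ground state of $-\Delta+|z|$ on $\R^{n-1}$, with eigenvalue $\nu>0$. It and its gradient also decay exponentially.

On the torus $[-2,2)^n$ let $I_k=(2^{-k},2^{1-k})$ for $k\ge1$, let $t_k$ be the midpoint of $I_k$, and put $\Lambda_k=4^k$. Define
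$$\rho(x)=\rho_0\bigl(\Lambda_k(x_n-t_k)\bigr)+\nu\Lambda_k^{-2/3}-\min(|x'|,1/2),\qquad x_n\in I_k,$$
and $\rho=1$ for all other $x_n$. With $a=I$, conditions \eqref{1.1} and \eqref{1.4} hold. The function
$$\varphi(\Lambda_k^{2/3}x')\,\psi\bigl(\Lambda_k(x_n-t_k)\bigr)$$
solves $-\Delta u=\Lambda_k^2\rho u$ in the region $|x'|<1/2$, $x_n\in I_k$. Let $u_k$ be its product with a smooth cutoff which is supported in this region and equals one for $|x'|\le1/4$, $|x_n-t_k|\le2^{-k}/4$. By the exponential decay, $\|(L-\Lambda_k^2)u_k\|_2=O(\Lambda_k^{-N})$ for every $N$. The same is then true of $\|u_k-\chi_{\Lambda_k}u_k\|_2$. Since $u_k\ge c$ on a ball of radius $\Lambda_k^{-1}$, it follows that $\|\chi_{\Lambda_k}u_k\|_\infty\ge c$ for large $k$. On the other hand,
$$\|u_k\|_2\le C\Lambda_k^{-(n-1)/3-1/2}=C\Lambda_k^{-(2n+1)/6},$$
which proves the proposition. \qed

\section{Estimates for Bochner Riesz means}

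Theorem \ref{theorem3} is a consequence of the following variant of \cite[Proposition 3.1]{S2}. We include the proof, which follows the one given there.

\begin{proposition}\label{prop4.1}
Let $L$ be as in \eqref{1.1}, and suppose that \eqref{3.2} holds for some $\alpha>0$. Then \eqref{1.7} holds for every $\delta>\alpha$.
\end{proposition}

For layered operators we have already verified \eqref{3.2}. When $n=4$ the logarithm is absorbed by increasing $\alpha$ slightly. In the setting of Theorem \ref{theorem1}, we split $[\lambda-\tau,\lambda+\tau]$ into $O(\tau)$ unit bands. Then \eqref{1.2} and orthogonality give $\|\chi_{\lambda,\tau}\|_{2\to\infty}^2\le C\tau\lambda^{n-1}$, which is \eqref{3.2} with $\alpha=(n-1)/2$.

\medskip

\noindent{\bf Proof of Proposition \ref{prop4.1}:} By duality and interpolation we may take $p=1$. Let $F(s)=(1-s^2)_+^\delta$, so that $S_\lambda^\delta=F(\sqrt L/\lambda)$. By the asymptotics of Bessel functions, away from the origin $\hat F(t)=\sum_\pm e^{\pm it}b_\pm(t)$, where the $b_\pm$ are symbols of order $-1-\delta$. A smooth dyadic decomposition of $\hat F$, followed by integration by parts, gives $F=\sum_{j\ge0}F_j$, where the $F_j$ are even and
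\begin{equation}\label{4.1}
\operatorname{supp}\hat F_j\subset[-2^j,2^j],\qquad|F_j(s)|\le C_N2^{-j\delta}\bigl(1+2^j|s-1|\bigr)^{-N},\quad s\ge0.
\end{equation}
It is enough to show that
\begin{equation}\label{4.2}
\|F_j(\sqrt L/\lambda)\|_{1\to1}\le C2^{-j(\delta-\alpha)}.
\end{equation}

Suppose first that $2^j\le\lambda$, and let $\tau=2^{-j}\lambda$. Cover the spectrum of $\sqrt L$ by the intervals $[(k-1)\tau,(k+1)\tau]$, $k\ge1$. By \eqref{4.1} and the dual form of \eqref{3.2},
$$\|F_j(\sqrt L/\lambda)\|_{1\to2}\le C2^{-j\delta}\tau^{n/2}\sum_{k\ge1}(1+|k-2^j|)^{-N}k^\alpha\le C\tau^{n/2}2^{-j(\delta-\alpha)}.$$
To estimate the $L^1$ operator norm we need only consider $f$ supported in a ball of radius $1/\tau$. By \eqref{2.2}, $F_j(\sqrt L/\lambda)f$ is then supported in a set of measure $O(\tau^{-n})$, and \eqref{4.2} follows from the Schwarz inequality.

If $2^j>\lambda$, then $|F_j(s/\lambda)|\le C_N2^{-j\delta}(1+|s-\lambda|)^{-N}$ for $s\ge0$. Using \eqref{3.2} with $\tau=1$ we get
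$$\|F_j(\sqrt L/\lambda)\|_{1\to2}\le C2^{-j\delta}\lambda^\alpha\le C2^{-j(\delta-\alpha)}.$$
Since $M$ has finite volume, this gives \eqref{4.2} in the remaining case. \qed

\end{document}
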